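\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Wu}{W^{\rm u}}
\newcommand{\Ws}{W^{\rm s}}
\newcommand{\Eu}{E^{\rm u}}
\newcommand{\Es}{E^{\rm s}}
\newcommand{\eps}{\varepsilon}

\title{A criterion for strong pluripotency near homoclinic tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

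\begin{abstract}
Let $f$ be a $C^r$ diffeomorphism of a closed surface, $r\in\{1,2,\dots,\infty,\omega\}$, with a horseshoe that has a homoclinic tangency. We show that $f$ is strongly pluripotent at a point of the horseshoe if and only if the upper exponential growth rate of the Jacobian along its orbit is not positive. Hence $f$ is strongly pluripotent for the whole horseshoe exactly when none of its periodic orbits expands area. This decides, in every Newhouse domain, a question of Kiriki, Li, Nakano, Soma and Vargas, who treated a neighborhood of an affine model for $2\le r<\infty$. A single real analytic perturbation realizes countably many prescribed orbits, each with total tracking error $O((\log N)^3)$ up to time $N$. We also characterize the $C^1$-open sets of surface diffeomorphisms that are strongly pluripotent for a horseshoe.
\end{abstract}

\maketitle

\section{Introduction}

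Let $f$ be a diffeomorphism of a closed surface $M$. The statistics of the forward orbit of a point $x$ are recorded by the empirical measures
\[
\delta^n_{x,f}=\frac1n\sum_{i=0}^{n-1}\delta_{f^i(x)} .
\]
If $f$ is $C^2$ and satisfies Axiom A, then for Lebesgue almost every $x$ they converge to a measure carried by an attractor. The many invariant measures of a horseshoe are then not observed. Takens' Last Problem \cite{T08} asks for persistent classes of systems with \emph{historic behavior}, that is, divergence of $(\delta^n_{x,f})_n$, on a set of positive Lebesgue measure.

Colli and Vargas \cite{CV01} found such behavior on wandering domains, after perturbing a thick affine horseshoe with a homoclinic tangency. Wandering domains with historic behavior occur densely in every dissipative Newhouse domain. This is due to Kiriki and Soma \cite{KS17} for $2\le r<\infty$, and to Berger and Biebler \cite{BB23} for $r=\infty,\omega$. In both works only part of the statistics can be prescribed. In \cite{KS17} the domain spends a large proportion of its time near one saddle. In \cite{BB23} the measures obtained are $t\mu+(1-t)\mu'$, where $\mu'$ is arbitrary but $\mu$ and $t\in(0,1)$ are imposed by the construction.

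Strong pluripotency, introduced by Kiriki, Nakano and Soma \cite{KNS}, asks for full control. After a small perturbation, a set of positive measure should follow any prescribed orbit of the horseshoe, outside a set of times of density zero. Kiriki, Li, Nakano, Soma and Vargas \cite{KLNSV} proved this in a $C^r$ neighborhood of a Colli--Vargas map, for $2\le r<\infty$. Both papers ask whether it holds in every Newhouse domain. Later work has dealt with blender-horseshoes in higher dimensions \cite{KLNS,ST} and with Anosov diffeomorphisms \cite{KLY}.

Theorem \ref{A} answers this question. There is one obstruction: a set of positive area cannot follow an orbit along which area grows exponentially. We prove that there is no other, in any regularity class from $C^1$ to $C^\omega$, and with no assumption on thickness or on the order of the tangency. Theorem \ref{B} gives a simultaneous and quantitative version. Theorem \ref{C} shows that, for $C^1$-open sets, the tangencies are also necessary.

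\section{Basic concepts and main results}

Throughout, $M$ is a closed real analytic surface embedded in some $\R^m$, and $r\in\{1,2,\dots,\infty,\omega\}$. Let $\Pi_z$ be the orthogonal projection onto $T_zM$. A \emph{polynomial vector field} is a field $z\mapsto\Pi_zV(z)$ with $V:\R^m\to\R^m$ polynomial. Such fields are $C^\infty$-dense. The flow of a vector field $Z$ is written $Z^t$.

For $r=\omega$, approximation means uniform approximation on a complex neighborhood of $M$. We fix this neighborhood in advance, relatively compact in a larger one to which $f$ and $\Pi$ extend. We shall make finitely many successive perturbations. Each is a composition with the time-one map of a small vector field that is holomorphic on the larger neighborhood, so the smaller one serves for all of them.

\subsection{Wandering domains and pluripotency}
A \emph{horseshoe} is a transitive, locally maximal hyperbolic Cantor set $\Lambda$. It has a \emph{homoclinic tangency} if $\Wu(a)$ and $\Ws(b)$ meet non-transversally for some $a,b\in\Lambda$. For $g$ near $f$, the continuations of $\Lambda$ and of $x\in\Lambda$ are written $\Lambda_g$ and $x_g$. A \emph{Newhouse domain} is an open set of diffeomorphisms throughout which the continuation of a horseshoe has a homoclinic tangency.

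As in \cite{KS17}, a \emph{wandering domain} is a non-empty connected open set whose forward images are pairwise disjoint and whose $\omega$-limit set is not a periodic orbit. Let $d_W$ be the first Wasserstein metric, which metrizes the weak$^*$ topology.

\begin{dfn}[\cite{KNS,KLNSV}]
The diffeomorphism $f\in\Diff^r(M)$ is \emph{pluripotent at} $x\in\Lambda$ if it is $C^r$-approximated by diffeomorphisms $g$ having a set $D$ of positive Lebesgue measure with $d_W(\delta^n_{y,g},\delta^n_{x_g,g})\to0$ for all $y\in D$. It is \emph{strongly pluripotent at} $x$ if one can achieve
\[
\lim_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\sup_{y\in D}\dist(g^n(y),g^n(x_g))=0 .
\]
It is \emph{(strongly) pluripotent for} $\Lambda$ if it is so at every point of $\Lambda$.
\end{dfn}

\subsection{The criterion}
Put
\[
J_f=\log|\det Df|,\qquad \bar J_f(x)=\limsup_{n\to\infty}\frac1n\log|\det Df^n(x)| .
\]
We shall often use that
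\begin{equation}\label{cont}
\sup_{x\in\Lambda}|\bar J_g(x_g)-\bar J_f(x)|\le\sup_{z\in\Lambda}|J_g(z_g)-J_f(z)|\longrightarrow0
\quad\text{as $g\to f$ in $C^1$.}
\end{equation}

\begin{mthm}\label{A}
Let $f\in\Diff^r(M)$, $r\in\{1,2,\dots,\infty,\omega\}$, have a horseshoe $\Lambda$ with a homoclinic tangency. For $x\in\Lambda$ the following are equivalent.
\begin{enumerate}[\rm(1)]
\item $f$ is strongly pluripotent at $x$.
\item $f$ is pluripotent at $x$.
\item $\bar J_f(x)\le0$.
\end{enumerate}
In particular, $f$ is (strongly) pluripotent for $\Lambda$ if and only if $|\det Df^n(P)|\le1$ whenever $P\in\Lambda$, $n\ge1$ and $f^n(P)=P$.
\end{mthm}

So the question of \cite{KNS,KLNSV} has an affirmative answer in every Newhouse domain whose horseshoe has no area-expanding periodic orbit, and a negative answer for every other horseshoe. For instance, the inverses of the maps in the main theorem of \cite{KLNSV} form a Newhouse domain, and they are pluripotent at no point of their horseshoes. The implication (2)$\Rightarrow$(3) is elementary; area growth is also the obstruction used in \cite{KLNS}. The substance of Theorem \ref{A} is (3)$\Rightarrow$(1), which we prove in a stronger form.

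\begin{mthm}\label{B}
Let $f$ and $\Lambda$ be as in Theorem \ref{A}, and let $x^1,x^2,\ldots\in\Lambda$ satisfy $\bar J_f(x^l)\le0$. Then there is a real analytic diffeomorphism $g$, arbitrarily $C^r$-close to $f$, with wandering domains $D_1,D_2,\dots$ such that, for every $l$, the diameter of $g^n(D_l)$ tends to zero exponentially and
\begin{equation}\label{rate}
\sum_{n=0}^{N-1}\sup_{y\in D_l}\dist(g^n(y),g^n(x^l_g))=O\big((\log N)^3\big).
\end{equation}
\end{mthm}

\begin{remark}\label{dense}
For $r\le\infty$, both theorems remain true if $f$ merely lies in an open set in which the maps with a homoclinic tangency of $\Lambda$ are dense. Indeed, Lemma \ref{lower} below makes the numbers $\bar J(x^l)$ uniformly negative by a small perturbation. By \eqref{cont} they stay negative for a nearby map with a tangency.
\end{remark}

\begin{remark}
No set $D$ of positive measure can make the sum in \eqref{rate} of order $o(\log N)$. Suppose that $g^n(D)$ stays within a small fixed distance of $g^n(x_g)$ for $N\le n\le (k+1)N$. Then $g^N(D)$ lies in a strip of area $O(e^{-ckN})$, whereas its area is at least $e^{-CN}\mathrm{Leb}(D)$. For a large fixed $k$, this is impossible for all large $N$.
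\end{remark}

\subsection{Persistent statistical properties}
Let $\mathcal P_g(\Lambda_g)$ be the set of $g$-invariant probability measures on $\Lambda_g$.

\begin{cor}\label{stat}
Let $f$ and $\Lambda$ be as in Theorem \ref{A}, and suppose that no periodic orbit of $\Lambda$ expands area. Let $\mu_1,\mu_2,\ldots\in\mathcal P_f(\Lambda)$, ergodic or not. Then some analytic $g$ arbitrarily $C^r$-close to $f$ has both of the following properties.
\begin{enumerate}[\rm(1)]
\item The continuation of each $\mu_l$ is a physical measure whose basin contains a wandering domain.
\item On some wandering domain, the accumulation set of $(\delta^n_{y,g})_n$ is all of $\mathcal P_g(\Lambda_g)$.
\end{enumerate}
\end{cor}

For example, all periodic orbits of the horseshoe can be made to carry physical measures at once. Item (2) removes the term $t\mu$ from the statistical conclusion of \cite[Theorem B]{BB23} for these horseshoes, also for $r=\infty,\omega$. By Theorem \ref{A}, the hypothesis on periodic orbits cannot be dropped.

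\subsection{The $C^1$ case}
A second problem in \cite{KLNSV} asks whether a surface diffeomorphism can be $C^1$-robustly pluripotent.

\begin{mthm}\label{C}
Let $\mathcal U\subset\Diff^1(M)$ be an open set on which a horseshoe $\Lambda_f$ is continued. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item Every $f\in\mathcal U$ is strongly pluripotent for $\Lambda_f$.
\item Every $f\in\mathcal U$ is pluripotent for $\Lambda_f$.
\item No $\Lambda_f$, $f\in\mathcal U$, has an area-expanding periodic orbit, and $\Lambda_f$ has a homoclinic tangency for a dense set of $f\in\mathcal U$.
\end{enumerate}
A non-empty such $\mathcal U$ exists if and only if some saddle periodic orbit has homoclinic tangencies for a dense subset of a non-empty open subset of $\Diff^1(M)$.
\end{mthm}

\subsection{Open problems and outline}
Theorem \ref{C} does not decide the second problem. It identifies it with a known obstruction to Smale's conjecture on the $C^1$-density of hyperbolicity on surfaces; see \cite{ABCD}. Also, unlike \cite{BB23}, we use infinitely many parameters. We do not know whether a typical finite-parameter family contains maps as in Theorem \ref{B}.

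The plan of joining infinitely many tangencies into a critical chain comes from \cite{CV01}, and was developed in \cite{KS17,BB23,KLNSV}. We depart from it in three ways. First, the tangencies are drawn from a supply that is available for \emph{every} nearby map (Sections \ref{s3} and \ref{s4}). Second, the whole chain is closed by a twist map built from one entire function of one variable (Sections \ref{s5} and \ref{s6}). Third, the tangencies are timed so that the derivative along the resulting orbit is almost conformal. Contraction of area then forces contraction of a disc (Section \ref{s7}). Cancelling expansion by exchanging the stable and unstable directions is an idea of Ma\~n\'e; see \cite{Bo}. The main results are deduced in Section \ref{s8}.

\section{Dissipative wild horseshoes}\label{s3}

In this section we move $f$ to an analytic map with strictly negative Jacobian exponents and a very thick robust tangency.

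\subsection{Lowering the Jacobian}

\begin{lem}\label{lower}
Let $\Lambda$ be a horseshoe of $f\in\Diff^r(M)$. There are $g$ arbitrarily $C^r$-close to $f$ and $\nu=\nu(g)>0$ such that
\begin{equation}\label{low}
J_g(z_g)\le J_f(z)-\nu\qquad(z\in\Lambda).
\end{equation}
If $r\ne1$, there is a smooth vector field $Z_0$ with the following property. Let $\Phi_s$ be a smooth family with $\Phi_0=\id$ whose initial velocity is sufficiently $C^1$-close to $Z_0$ along $\Lambda$. Then one can take $g=f\circ\Phi_s$ for any small $s>0$.
\end{lem}

\begin{proof}
\emph{The case $r\neq1$.} Let $Z$ be the initial velocity and $g=f\circ\Phi_s$. The $f$-orbits in $\Lambda$ are pseudo-orbits of $g$ with error at most $Cs\max_\Lambda|Z|+O(s^2)$. Lipschitz shadowing gives a bound of the same form for $\dist(z,z_g)$. Since $J_f$ is Lipschitz,
\[
J_g(z_g)=J_f(\Phi_s(z_g))+J_{\Phi_s}(z_g)\le J_f(z)+s\big(\operatorname{div}Z(z)+C'\max_\Lambda|Z|\big)+O(s^2),
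\]
with $C'$ independent of $Z$. Cover $\Lambda$ by finitely many small open sets with disjoint closures. On each, let $Z_0=-(x\partial_x+y\partial_y)$ in normal coordinates centered in that set. The coefficient of $s$ is then less than $-1$ for all $Z$ near $Z_0$. For $r=\omega$, use the flow of a polynomial approximation of $Z_0$.

\emph{The case $r=1$.} We show that a \emph{smooth} $f$ admits, for small $s>0$, a perturbation of $C^1$-size at most $C_0s$ satisfying \eqref{low} with $\nu=s/2$. Here $C_0$ and the range of $s$ will be uniform on a $C^1$ neighborhood. This suffices: fix $s$, and then replace $f$ by a smooth approximation for which the middle term of \eqref{cont} is less than $s/4$.

By \cite[Chapter 4 and Appendices 1, 2]{PT}, $\Lambda$ is covered by the interiors of disjoint small Markov boxes with $C^1$ coordinates $(\xi,\eta)$ as follows. The coordinate lines are close to $\Eu$ and $\Es$, the coordinate $\eta$ takes values in a disjoint union $I$ of intervals, and $\eta\circ f^{-1}=S\circ\eta$ near $\Lambda$. The map $S$ is a $C^1$ local diffeomorphism defined on a compact neighborhood $N$ of $\Sigma=\eta(\Lambda)$. Moreover $\Sigma=\bigcap_{n\ge0}S^{-n}(N)$, and $\Sigma$ has Lebesgue measure zero.

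Let $\chi:I\to[0,1]$ be continuous, supported in $N$ and equal to $1$ on $\Sigma$. Below, $o(1)$ refers to shrinking the support of $\chi$ to $\Sigma$. Put $w(\eta)=\exp(-s\sum_n\chi(S^n\eta))$, the sum being over the times before the orbit leaves $N$. Then $0<w\le1$ off $\Sigma$, $w\to1$ almost everywhere, and $w=e^{-s\chi}\,w\circ S$ on $N$. So $w$ has a primitive $h=\id+o(1)$, which is a homeomorphism onto its image. Let $\widetilde S=h\circ S\circ h^{-1}$. On each interval of $N$,
\[
\widetilde S(h(\eta_2))-\widetilde S(h(\eta_1))=\int_{\eta_1}^{\eta_2}e^{s\chi}S'w=\int_{h(\eta_1)}^{h(\eta_2)}(e^{s\chi}S')\circ h^{-1}.
\]
Hence $\widetilde S$ is $C^1$. On a fixed smaller neighborhood of $\Sigma$, we can write $\widetilde S=S\circ\varphi$ with $\varphi=\id+o(1)$ and $\varphi'=e^{s\chi\circ h^{-1}}+o(1)$.

Take a fixed cut-off function $\zeta$, equal to $1$ near $\Lambda$ and supported where all these objects are defined. Put
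\[
\Phi(\xi,\eta)=\big(\xi,\ \eta+\zeta(\xi,\eta)(\varphi(\eta)-\eta)\big),\qquad g=\Phi^{-1}\circ f .
\]
The $C^0$-size of $\Phi$ is $o(1)$. Its $C^1$-size is $O(s)+o(1)$, where the constant depends only on the angle between $\Eu$ and $\Es$. Thus $z_g=z+o(1)$, and $\eta\circ g^{-1}=\widetilde S\circ\eta$ on $\Lambda_g$. It follows that $\eta(\Lambda_g)\subset h(\Sigma)$, where $\varphi'=e^s+o(1)$. Therefore $J_g(z_g)=J_f(z)-s+o(1)$.
\end{proof}

\subsection{Analytic perturbations of a tangency}
The next proof replaces bump functions by analytic approximations, as in \cite{BT}. Note that a point of tangency of $\Lambda$ does not lie in $\Lambda$, and that its orbit accumulates only on $\Lambda$.

\begin{lem}\label{keep}
Let $f$ be analytic, let $\Wu(a)$ and $\Ws(b)$ be tangent at $q$, with $a,b\in\Lambda$, and let $Z_0$ be a smooth vector field. There is a smooth family $\Phi_s$ of time-one maps of small polynomial fields, with $\Phi_0=\id$, such that:
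\begin{enumerate}[\rm(1)]
\item its initial velocity is as $C^1$-close to $Z_0$ along $\Lambda$ as we wish;
\item for $f\circ\Phi_s$ and all small $s>0$, the continuations of the two leaves have a quadratic tangency.
\end{enumerate}
Moreover, a quadratic tangency is unfolded generically by $f\circ Z_1^\mu$ for some polynomial field $Z_1$.
\end{lem}

\begin{proof}
In a chart centered at $q$, write the two continued arcs as graphs. Let $\mathcal D(g)\in\R^3$ be the $2$-jet at $0$ of the difference of the two functions. It is smooth along smooth families, and
$\mathcal L(Z)=\frac{d}{ds}\mathcal D(f\circ Z^s)|_{s=0}$
is linear and $C^\infty$-continuous in $Z$. If $Z$ is supported near $q$, the unstable arc is unchanged and the stable arc is moved by $Z^{-s}$. So $\mathcal L$ maps the fields supported near $q$ onto $\R^3$. By density, there are polynomial fields $Z_1,Z_2,Z_3$ mapped to the standard basis. The field $Z_1$ gives the last assertion.

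Modify $Z_0$ near $q$ so that $\mathcal L(Z_0)=0$. Approximate it by a polynomial field and subtract a small combination of the $Z_i$, to obtain a polynomial field $Z$ with $\mathcal L(Z)=0$. Let $\Phi_{s,t}$ be the time-one map of $sZ+\sum t_iZ_i$. By the implicit function theorem, the equation $\mathcal D(f\circ\Phi_{s,t})=\mathcal D(f)+(0,0,s^2)$ has a smooth solution $t(s)=O(s^2)$. Take $\Phi_s=\Phi_{s,t(s)}$.
\end{proof}

\begin{lem}\label{move}
Let $f$ be analytic, let $\Lambda$ have a quadratic tangency, and let $P\in\Lambda$ be periodic. After an arbitrarily small analytic perturbation, $\Wu(P)$ and $\Ws(P)$ have a quadratic tangency.
\end{lem}

\begin{proof}
Let the tangent leaves be $\Wu(a)$ and $\Ws(b)$. Suppose that $a_n\to a$ and $b_n\to b$ in some horseshoe. By the intermediate value theorem, a generic unfolding contains parameters $\mu_n\to0$ at which the continuations of $\Wu(a_n)$ and $\Ws(b_n)$ are quadratically tangent. We use this twice.

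Let $\Lambda_0$ be the mixing component of $\Lambda$ containing $P$. After iterating the tangency, we have $a\in\Lambda_0$ and $b\in f^j(\Lambda_0)$ for some $j$. By the observation above, we may assume that stable leaves of $f^j(\Lambda_0)$ accumulate on that of $b$ from both sides. Some of them cross $\Wu(a)$ transversally. The images of such an intersection under $f^j,f^{2j},\dots$ form a cycle. So $\Lambda_0$ and $f^j(\Lambda_0)$ are homoclinically related for an iterate of $f$ that fixes $P$. They therefore lie in a common horseshoe of this iterate, in which $\Wu(P)$ and $\Ws(P)$ are dense. Apply the observation again.
\end{proof}

\subsection{Thick horseshoes}
A \emph{gap} of a Cantor set in $\R$ is a component of its complement. The set has \emph{thickness at least} $\tau$ if any two distinct gaps $U,U'$, not both unbounded, satisfy $\dist(U,U')\ge\tau\min\{|U|,|U'|\}$.

We use Newhouse's theorem \cite{N79} in the form established by its proof in \cite[Chapter 6]{PT}. For the continuity statements see \cite[Chapter 4 and Appendix 1]{PT}. The construction is also summarized in \cite[Section 3]{KS17}.

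\begin{thm}[Newhouse; Palis--Takens]\label{newhouse}
Let $(F_\mu)$ be a smooth family of surface diffeomorphisms. Let $P$ be a fixed point of $F_0$ with eigenvalues $0<\lambda_0<1<\sigma_0$, where $\lambda_0\sigma_0<1$ and $\log\lambda_0/\log\sigma_0\notin\mathbb Q$. Suppose that $P$ has a transverse homoclinic point, and a quadratic homoclinic tangency that unfolds generically. Then there is $\tau>0$ such that, for every $T>0$, the following holds for some arbitrarily small $\mu$.

The map $F_\mu$ has horseshoes $\Gamma_1,\Gamma_2$ homoclinically related to the continuation of $P$. For $G$ in a $C^3$ neighborhood of $F_\mu$, there are a $C^1$ embedding $\gamma_G:[0,1]\to M$ and Cantor sets $\Sigma^1_G,\Sigma^2_G\subset(0,1)$, continuous in $G$ for the $C^1$ and Hausdorff topologies, such that:
\begin{enumerate}[\rm(a)]
\item $\Sigma^1_G$ and $\Sigma^2_G$ have thickness at least $\tau$ and $T$, respectively;
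\item $\Sigma^1_G$ has a point in the interior of the convex hull of $\Sigma^2_G$, and a point outside this hull;
\item for $s\in\Sigma^1_G\cap\Sigma^2_G$, the point $\gamma_G(s)$ is a tangency between leaves of $G^{m_0}(\Wu_{\rm loc}(\Gamma_{1,G}))$ and $G^{-m_0}(\Ws_{\rm loc}(\Gamma_{2,G}))$, with $m_0$ independent of $G$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prep}
Let $f,\Lambda,x^l$ be as in Theorem \ref{B}, and let $\mathcal V$ be a $C^r$ neighborhood of $f$. There is $\tau>0$ such that, for every $T>0$, the set $\mathcal V$ contains an analytic diffeomorphism with the following properties. We denote it again by $f$, and drop the subscripts on continuations.
\begin{enumerate}[\rm(P1)]
\item $\bar J_f(x^l)\le-2\nu$ for all $l$, for some $\nu>0$.
\item An iterate $f^\ell$ has a chain transitive hyperbolic set $K_0$ containing a fixed point of $f^\ell$, a mixing component $\Lambda_0=f^\ell(\Lambda_0)$ of $\Lambda$, and two horseshoes $\Gamma_1,\Gamma_2$ of $f^\ell$.
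\item For all $G$ that are $C^3$-close to $f^\ell$, there are $\gamma_G,\Sigma^1_G,\Sigma^2_G$ as in Theorem \ref{newhouse}.
\end{enumerate}
\end{prop}

\begin{proof}
We first obtain an analytic map with (P1) and a quadratic tangency. For $r=\omega$, apply Lemma \ref{keep} to the field $Z_0$ of Lemma \ref{lower}.

For $r\le\infty$, apply Lemma \ref{lower} and approximate the result by a smooth map that still satisfies (P1). The continued arcs are $C^1$-close to the tangent ones. So a $C^\infty$-small perturbation supported near the tangency makes them quadratically tangent, without changing the map near the horseshoe. Approximate a generic unfolding of this tangency by an analytic family. By the intermediate value theorem, some member of this family has a quadratic tangency.

By \eqref{cont}, (P1) survives all further small perturbations, with a smaller $\nu$. Some limit $\mu$ of the empirical measures of $x^1$ satisfies $\int J_f\,d\mu<0$. Periodic measures are dense in $\mathcal P_f(\Lambda)$ \cite{S74}, so $\Lambda$ contains an area-contracting periodic point $P$. By Lemma \ref{move}, we may assume that $\Wu(P)$ and $\Ws(P)$ are quadratically tangent.

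Next apply Lemma \ref{keep} to a field with $Z_0=0$ and $DZ_0=\id$ on the orbit of $P$. This field increases the logarithms of the moduli of both eigenvalues at the same rate, so it changes their ratio with non-zero speed. Hence we may take the ratio irrational.

Let $\ell$ be twice the period of $P$, and apply Theorem \ref{newhouse} to $(f\circ Z_1^\mu)^\ell$. Let $\Lambda_0$ be the mixing component containing $P$. Take for $K_0$ the union of $\Lambda_0$, $\Gamma_1$, $\Gamma_2$ and finitely many transverse heteroclinic orbits joining them in both directions.
\end{proof}

\section{Branching Lemma}\label{s4}

Sufficiently thick Cantor sets have large intersections; see \cite{HKY}. We need a version that is local and stable under perturbation. Given $\tau>0$, put
\begin{equation}\label{T}
\kappa_0=\min\{1/4,\tau/10\},\qquad \kappa=\kappa_0^2/5,\qquad T=2\kappa^{-2}.
\end{equation}
Let $\Sigma^1,\Sigma^2$ have thickness at least $\tau$ and $T$. Call $I=[s-d,s+d]$ \emph{good} if $s\in\Sigma^1$, $0<d<\diam\Sigma^1$, and every point of $I$ is at distance less than $\kappa d$ from $\Sigma^2$. If the two sets are slightly perturbed in the Hausdorff metric, a small translate of a good interval is still good.

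\begin{lem}[Branching Lemma]\label{branch}
Under condition {\rm(b)} of Theorem \ref{newhouse}, there is a good interval. Every good interval $I$ of radius $d$ contains two good intervals of radius $\kappa d$ at distance at least $3\kappa d$ from each other. Consequently, for every $j\ge1$, the set $I\cap\Sigma^1\cap\Sigma^2$ contains $2^j$ points at mutual distance at least $\kappa^jd$.
\end{lem}

\begin{proof}
Take $s\in\Sigma^1$ in the interior of the hull of $\Sigma^2$, at distance $2d$ from the nearer endpoint. Then $\diam\Sigma^1\ge2d$. A gap of $\Sigma^2$ meeting $[s-d,s+d]$ is bounded and lies within $3d$ of an unbounded gap. Its length is therefore at most $3d/T<\kappa d$, and the interval is good.

Now let $I=[s-d,s+d]$ be any good interval. For $0<e\le d$, some point of $\Sigma^1$ has distance from $s$ in $[\kappa_0e,e/2]$. Otherwise the intervals $s\pm[\kappa_0e,e/2]$ would lie in distinct gaps of length at least $e/4$, at distance at most $2\kappa_0e<\tau e/4$ from each other. These gaps cannot both be unbounded, since $\diam\Sigma^1>d$. This contradicts the thickness bound.

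Taking $e=d$ and $e=\kappa_0d$, and including $s$ itself, we get three points $s_i\in\Sigma^1$ within $d/2$ of $s$ and at mutual distance at least $5\kappa d$. Let $I_i=[s_i-\kappa d,s_i+\kappa d]$. A gap of $\Sigma^2$ meeting $I_i$ has length less than $2\kappa d$, for otherwise it would contain a point of $I$ at distance at least $\kappa d$ from $\Sigma^2$. So it meets only one $I_i$. If $I_i$ is not good, it meets a gap of length at least $2\kappa^2d$. Two such gaps are at distance at least $2T\kappa^2d=4d>|I|$. Hence at most one $I_i$ is not good.

The last assertion follows by iteration, since a nested sequence of good intervals with radii tending to zero shrinks to a point of $\Sigma^1\cap\Sigma^2$.
\end{proof}

From here until the end of Section \ref{s7}, $f$ is the analytic map of Proposition \ref{prep}, with $T$ given by \eqref{T}. We write $\gamma_g$ and $\Sigma^i_g$ for the objects attached to $G=g^\ell$. Fix a nested sequence of good intervals for $f$ shrinking to a point $s_*$, and put
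\[
q=\gamma_f(s_*),\qquad K=\bigcup_{i=0}^{\ell-1}f^i(K_0),\qquad \widehat K=K\cup\{f^n(q):n\in\Z\}.
\]
The set $K$ is hyperbolic and contains $\Lambda$. The point $q$ is a tangency between leaves of $K$, so $q\notin K$. Hence $\widehat K$ is compact and the points $f^n(q)$ are isolated in it. Let $E\subset T_qM$ be the common tangent line of the two leaves.

\section{Broken Orbit Lemma}\label{s5}

\subsection{Twist perturbations}
Choose $e\in T_qM$ orthogonal neither to $E$ nor to $\gamma_f'(s_*)$. If $e$ is short enough, the polynomial $|z-q+e|^2-|e|^2$ is positive on $\widehat K\setminus\{q\}$. A positive multiple $u$ of it then satisfies
\begin{equation}\label{u}
u(q)=0,\qquad u\ge3\ \text{ on }\widehat K\setminus\{q\},\qquad du|_E\ne0,\qquad (u\circ\gamma_f)'(s_*)\ne0 .
\end{equation}
Let $w\in T_qM$ be non-zero and orthogonal to $e$. With gradients taken in $M$, set
\[
Y=|\nabla u|^2\,\Pi w-\langle\Pi w,\nabla u\rangle\nabla u .
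\]
This analytic vector field satisfies $Yu=0$ and $Y(q)\notin E$. For an entire function $p$ that is real on $\R$, define
\[
\phi_p(z)=Y^{p(u(z))}(z),\qquad g_p=f\circ\phi_p .
\]
The map $\phi_p$ is the time-one map of $(p\circ u)Y$. Fix $R>4$ with $|u|\le R-1$ on our larger complex neighborhood of $M$, which we take bounded, and put $\|p\|=\max_{|z|\le R}|p(z)|$. Then $g_p\to f$ in the $C^\omega$ sense as $\|p\|\to0$.

Let $\sigma$ be a smooth arc through $q$, tangent to $E$ and parametrized by $u$. Define charts at $q$ and $f(q)$ by
\[
\psi_q(\xi,\eta)=Y^\eta(\sigma(\xi)),\qquad \psi_{f(q)}(\xi,\eta)=f(\psi_q(\eta,\xi)).
\]
In these charts the step through the tangency is
\begin{equation}\label{henon}
\psi_{f(q)}^{-1}\circ g_p\circ\psi_q(\xi,\eta)=(\eta+p(\xi),\ \xi).
\end{equation}

\subsection{Charts and chains}
Extend the hyperbolic splitting of $K$ to $\widehat K$ by
\[
(\Eu,\Es)(f^n(q))=\begin{cases}(Df^nE,\ \R\,Df^nY(q))&n\le0,\\ (\R\,Df^nY(q),\ Df^nE)&n\ge1.\end{cases}
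\]
It is continuous by the inclination lemma, and invariant except at the step $q\mapsto f(q)$. There are continuous norms on $\Eu$ and $\Es$ and a number $\lambda<1$ such that
\[
A(z):=\|Df|_{\Eu(z)}\|\ge\lambda^{-1},\qquad B(z):=\|Df|_{\Es(z)}\|\le\lambda\qquad(z\in\widehat K\setminus\{q\}),
\]
and such that the coordinate vectors of $\psi_q$ and $\psi_{f(q)}$ at the origin have norm one. To see this, extend adapted norms from $K$ continuously, with the prescribed values at $q$ and $f(q)$. With a slightly weaker rate $\lambda$, the inequalities fail at only finitely many points. They hold for the total expansion and contraction along long enough orbit segments ending at $q$ or starting at $f(q)$. Redefine the norms at the intermediate points so that these totals are spread evenly.

For the other points $z\in\widehat K$, put $\psi_z(\xi,\eta)=\exp_z(\xi e^{\rm u}+\eta e^{\rm s})$, with unit vectors $e^{\rm u}\in\Eu(z)$ and $e^{\rm s}\in\Es(z)$.

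We now choose small constants $\eps,\rho,\delta,\eps_0>0$, in this order. The smallness required of $\eps$ depends only on $f$, $\nu$ and the norms; it is used in Lemmas \ref{broken} and \ref{disc}. Let $Q=[-\rho,\rho]^2$, with the maximum norm. By \eqref{u}, we may assume that
\begin{equation}\label{sep}
|u|\le1\ \text{ on }\psi_q(Q),\qquad u\ge2\ \text{ on }\psi_z(Q)\quad(z\ne q).
\end{equation}

A \emph{chain} is a sequence $(c_n)_{n\in\Z}$ in $\widehat K$ with $\dist(f(c_n),c_{n+1})\le\delta$, together with a \emph{label} $u_t\in[-\rho,\rho]$ for each $t$ with $c_t=q$. These times $t$ are called \emph{critical}. For $\delta$ small, $c_{t+1}=f(q)$ at every critical time. For non-critical $n$ and $\|p\|<\eps_0$, our choices give, on $Q$,
\begin{equation}\label{G}
\begin{gathered}
G_n:=\psi_{c_{n+1}}^{-1}\circ g_p\circ\psi_{c_n}=\operatorname{diag}(A_n,B_n)+(R_n^1,R_n^2),\\
|A_n|=A(c_n),\quad |B_n|=B(c_n),\quad |R_n|\le\eps\rho,\quad\|DR_n\|\le\eps .
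\end{gathered}
\end{equation}
The second derivatives of the $G_n$ are uniformly bounded. By \eqref{cont}, we may also assume that
\begin{equation}\label{nu}
\bar J_{g_p}(x^l_{g_p})\le-\nu\qquad\text{for all $l$, whenever }\|p\|<\eps_0 .
\end{equation}

\subsection{Broken orbits}
Between consecutive critical times we solve a boundary value problem of Shilnikov type, both for the orbit and for two line fields along it; compare the implicit representations used in \cite{BB23}.

\begin{lem}[Broken Orbit Lemma]\label{broken}
There are $C>0$ and $\theta\in(0,1)$ with the following property. For each chain and each $p$ with $\|p\|<\eps_0$, there is a unique sequence $X_n=(\xi_n,\eta_n,\alpha_n,\beta_n)\in Q\times[-\frac12,\frac12]^2$ such that:
\begin{itemize}
\item for non-critical $n$, the map $G_n$ sends $(\xi_n,\eta_n)$ to $(\xi_{n+1},\eta_{n+1})$, and its derivative there sends $\R(1,\alpha_n)$ to $\R(1,\alpha_{n+1})$ and $\R(\beta_n,1)$ to $\R(\beta_{n+1},1)$;
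\item for critical $t$, we have $\xi_t=\eta_{t+1}=u_t$ and $\beta_t=\alpha_{t+1}=0$.
\end{itemize}
Moreover:
\begin{enumerate}[\rm(1)]
\item for a fixed chain, $|X_n(p)-X_n(\tilde p)|\le C\|p-\tilde p\|_{C^1([2,R-1])}$;
\item if two chains and their labels agree on $[n-L,n+L]$, their sequences for the same $p$ differ at time $n$ by at most $C\theta^L$.
\end{enumerate}
\end{lem}

\begin{proof}
Define an operator $X\mapsto X'$ on sequences. For critical $t$, let $\xi'_t,\eta'_{t+1},\beta'_t,\alpha'_{t+1}$ be the prescribed values. For non-critical $n$, put
\[
\xi_n'=A_n^{-1}\big(\xi_{n+1}-R^1_n(\xi_n,\eta_n)\big),\qquad \eta'_{n+1}=B_n\eta_n+R_n^2(\xi_n,\eta_n),
\]
and define $\alpha'_{n+1}$ and $\beta'_n$ by
\[
(1,\alpha'_{n+1})\parallel DG_n(\xi_n,\eta_n)(1,\alpha_n),\qquad
(\beta'_n,1)\parallel DG_n(\xi_n,\eta_n)^{-1}(\beta_{n+1},1).
\]
The required sequences are exactly its fixed points. By \eqref{G}, for small $\eps$ the operator preserves $(Q\times[-\frac12,\frac12]^2)^{\Z}$. The new positions are $(\lambda+\eps)$-Lipschitz in the positions and do not depend on the slopes. The new slopes are $(\lambda^2+O(\eps))$-Lipschitz in the slopes and uniformly Lipschitz in the positions. So the operator is a $\theta$-contraction, for some $\theta<1$, in a supremum norm in which the slopes carry a small fixed weight. This gives existence and uniqueness.

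By \eqref{sep}, the $C^1$-distance between the maps $G_n$ for $p$ and $\tilde p$ is at most a constant times $\|p-\tilde p\|_{C^1([2,R-1])}$. The same bound holds for the distance between the two operators, which gives (1).

Finally, $X'_i$ depends only on the chain and the sequence at times $i-1,i,i+1$. In the situation of (2), let $E_j$ be the largest weighted difference between the two fixed points on $[n-j,n+j]$. Then $E_j\le\theta E_{j+1}$ for $j<L$, which gives (2).
\end{proof}

The \emph{defect} of a chain at a critical time $t$ is
\[
\Delta_t(p)=(\xi_{t+1}-\eta_t,\ \beta_{t+1}-\alpha_t).
\]
We say that $p$ \emph{closes} the chain at $t$ if
\begin{equation}\label{close}
(p(u_t),p'(u_t))=\Delta_t(p).
\end{equation}
By \eqref{henon}, this means exactly that $g_p$ sends the point at time $t$ to the point at time $t+1$, with derivative
\begin{equation}\label{swap}
(1,\alpha_t)\mapsto(\beta_{t+1},1),\qquad(\beta_t,1)=(0,1)\mapsto(1,0)=(1,\alpha_{t+1}).
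\end{equation}
The left side of \eqref{close} involves $p$ on $[-1,1]$, while the right side involves only $p$ on $[2,R-1]$. This separation is what makes the equations solvable.

\begin{lem}\label{supply}
After decreasing $\eps_0$, there are $n_0,b_0,b_1>0$ with the following property. Let $\|p\|<\eps_0$, and let $S\subset\R$ have at most $k$ points, where $k\ge1$. Then there is a chain such that:
\begin{enumerate}[\rm(1)]
\item its only critical time is $0$, and $p$ closes it there;
\item its label is at distance at least $b_0k^{-b_1}$ from $S$;
\item $c_n\in K_0$ whenever $n\in\ell\Z$ and $|n|>n_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $n_0$ large, then a sufficiently small good interval for $f$ containing $s_*$, of radius $d$, and then decrease $\eps_0$. For $g=g_p$, a small translate $I$ of this interval is good. By \eqref{u}, $|(u\circ\gamma_g)'|\ge b>0$ on $I$, with $b$ independent of $p$.

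Choose $j$ with $k<2^j\le2k$. By Lemma \ref{branch}, $u\circ\gamma_g$ takes on $I\cap\Sigma^1_g\cap\Sigma^2_g$ at least $2^j$ values at mutual distance at least $b\kappa^jd$. One of them, say $u(z)$ with $z=\gamma_g(s)$, is at distance at least $b\kappa^jd/2$ from $S$. This is a bound of the form (2).

By Theorem \ref{newhouse}(c), $z$ is a tangency of $\Wu(a_g)$ and $\Ws(a'_g)$, for some $a\in\Gamma_1$ and $a'\in\Gamma_2$. The backward and forward orbits of $z$ approach those of $a_g$ and $a'_g$ at a uniform exponential rate. Put
\[
c_n=f^n(a)\ \ (n<-n_0),\qquad c_n=f^n(q)\ \ (|n|\le n_0),\qquad c_n=f^n(a')\ \ (n>n_0),
\]
with label $u(z)$. By the order of our choices, $g^n(z)$ is as close to $c_n$ as we wish, uniformly in $n$. So this is a chain satisfying (3), and $g^n(z)\in\psi_{c_n}(Q)$ for all $n$.

For $n\le0$, the tangent line to the unstable leaf at $g^n(z)$ has slope $|\alpha_n|\le\frac12$. This holds for $n<-n_0$ because the leaf is close to that of $c_n$, and for the other $n\le0$ by invariance of the cone. Likewise, for $n\ge1$ the stable leaf has inverse slope $|\beta_n|\le\frac12$. Define the remaining slopes by iterating $\beta_0=0$ backward and $\alpha_1=0$ forward. By uniqueness, the resulting sequence is that of Lemma \ref{broken}. Since it comes from a true orbit and the two leaves are tangent, \eqref{close} holds.
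\end{proof}

\section{Critical Chain Lemma}\label{s6}

\subsection{Interpolation}

\begin{lem}\label{interp}
Let $(u_\iota)$ be at most $k\log k$ points of $[-1,1]$, at mutual distance at least $b_0(k\log k)^{-b_1}$. There is a linear map $H$ that assigns to real data $v=(v_\iota,v'_\iota)_\iota$ an entire function $Hv$, real on $\R$, with value $v_\iota$ and derivative $v_\iota'$ at $u_\iota$, and such that
\[
\max_{|z|\le R'}|Hv(z)|\le e^{C(R')k^{3/2}}|v|\quad(R'>0),\qquad \|Hv\|_{C^1([2,R-1])}\le o_k(1)\,|v| .
\]
Here $|v|$ is the maximum norm, and neither $C(R')$ nor $o_k(1)$ depends on the points.
\end{lem}

\begin{proof}
Let $e_\iota(z)=\prod_{\iota'\ne\iota}(z-u_{\iota'})/(u_\iota-u_{\iota'})$ and $N=k^{3/2}$. Put
\[
Hv(z)=\sum_\iota e_\iota(z)^2\,e^{-N(z-u_\iota)}\Big(v_\iota+\big(v_\iota'+(N-2e_\iota'(u_\iota))v_\iota\big)(z-u_\iota)\Big).
\]
This function has the required values and derivatives. On any fixed disc, all factors except the exponential are bounded by $\exp(O(k\log^2k))$, times $|v|$ for the last one. This gives the first estimate. For $\operatorname{Re}z\ge3/2$, the exponential has modulus at most $e^{-N/2}$. The second estimate then follows from Cauchy's inequality.
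\end{proof}

\subsection{Creation of the critical chains}
The function $\varphi=\log(A/B)$ is bounded on $\Lambda$ between two positive constants. Put $S_l(n)=\sum_{i=0}^{n-1}\varphi(f^i(x^l))$. Let $t_{l,k}$ be the least $n\ge0$ with $S_l(n)\ge e^{\eps k}$ and $f^n(x^l)\in\Lambda_0$. Every orbit in $\Lambda$ visits $\Lambda_0$ at least once in $\ell$ steps, so, uniformly in $l$ and $k$,
\begin{equation}\label{times}
S_l(t_{l,k})=e^{\eps k}+O(1).
\end{equation}

By (P2), there is a multiple $\ell'$ of $\ell$ such that any two points of $K_0$ are joined by a $\delta$-pseudo-orbit of $f$ in $K$ with exactly $\ell'$ steps. Put $L_k=\ell k^2$, and define the \emph{windows}
\[
W_{l,k}=\{n:|n-t_{l,k}|\le L_k+\ell'\}.
\]
Let $k_0$ be a large integer. By \eqref{times}, we may assume that $L_k>n_0$ and $t_{l,k}-t_{l,k-1}\ge3(L_k+\ell')$ for all $k\ge k_0$ and all $l$. We use the index sets
\[
\mathcal J_k=\{(l,j):k_0\le j\le k,\ 1\le l\le\log j\},\qquad\mathcal J=\bigcup_k\mathcal J_k .
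\]
Note that $\#\mathcal J_k\le k\log k$.

\begin{lem}[Critical Chain Lemma]\label{chain}
If $k_0$ is large, there are an entire function $p$ with $\|p\|<\eps_0$ and chains $\mathbf c^1,\mathbf c^2,\dots$ with the following properties. The critical times of $\mathbf c^l$ are the $t_{l,k}$ with $(l,k)\in\mathcal J$. Outside the corresponding windows, $c^l_n=f^n(x^l)$. The function $p$ closes every chain at every critical time. Moreover, $\|p\|\to0$ as $k_0\to\infty$.
\end{lem}

\begin{proof}
Start with $p_{k_0-1}=0$ and the chains $(f^n(x^l))_n$, which have no critical time. Suppose that at stage $k-1$ we have chains with critical times indexed by $\mathcal J_{k-1}$, all closed by $p_{k-1}$, and that $\|p_{k-1}\|<\eps_0$.

\smallskip
\noindent\emph{Step 1: inserting new tangencies.}
For each $l\le\log k$ in turn, apply Lemma \ref{supply} to $p_{k-1}$, with $S$ the set of all labels chosen so far. Let $(d_n)$ be the resulting chain and $t=t_{l,k}$. Modify the $l$-th chain in $W_{l,k}$ as follows. Put $c_{t+n}=d_n$ for $|n|\le L_k$, with the same label. Join $f^{t-L_k-\ell'}(x^l)$ to $d_{-L_k}$, and $d_{L_k}$ to $f^{t+L_k+\ell'}(x^l)$, by pseudo-orbits in $K$ with $\ell'$ steps. This is possible because these four points lie in $K_0$.

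The labels $u_\iota$, $\iota\in\mathcal J_k$, satisfy the hypothesis of Lemma \ref{interp}. Let $\Delta^k(p)$ be the vector of all defects of the new chains, and put $\mathbf j(p)=(p(u_\iota),p'(u_\iota))_{\iota\in\mathcal J_k}$.

Within distance $L_k$ of a new critical time, the new chain agrees with a translate of $(d_n)$. Within distance $L_k$ of an old critical time, it agrees with the old chain. In both cases the comparison chain is closed by $p_{k-1}$. So Lemma \ref{broken}(2) gives
\begin{equation}\label{err}
|\Delta^k(p_{k-1})-\mathbf j(p_{k-1})|\le C_1\theta^{L_k},
\end{equation}
with $C_1$ independent of $k$ and $k_0$.

\smallskip
\noindent\emph{Step 2: closing all the chains.}
Let $H$ be given by Lemma \ref{interp}. We look for $p_k=p_{k-1}+Hv$ with $|v|\le2C_1\theta^{L_k}$. For such $v$,
\begin{equation}\label{incr}
\max_{|z|\le R'}|Hv(z)|\le2C_1\theta^{\ell k^2}e^{C(R')k^{3/2}} .
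\end{equation}
The right side is summable in $k$ for every $R'$. For $R'=R$, its sum over $k\ge k_0$ tends to zero as $k_0\to\infty$. So if $k_0$ is large, all the functions $p_{k-1}+Hv$ have norm less than $\eps_0/2$.

Since $\mathbf j(Hv)=v$, the closing equations read
\[
v=\Delta^k(p_{k-1}+Hv)-\mathbf j(p_{k-1}).
\]
By Lemma \ref{broken}(1) and the second estimate of Lemma \ref{interp}, the right side is $\frac12$-Lipschitz in $v$ when $k_0$ is large. By \eqref{err}, it maps the ball $|v|\le2C_1\theta^{L_k}$ into itself. Its fixed point defines $p_k$ and completes the induction.

\smallskip
\noindent\emph{Step 3: the limit.}
By \eqref{incr}, $p_k$ converges locally uniformly on $\mathbb C$ to an entire function $p$, and $\|p\|\to0$ as $k_0\to\infty$. Each chain is eventually constant on every bounded set of times, which defines $\mathbf c^l$. By parts (1) and (2) of Lemma \ref{broken}, each equation \eqref{close} passes to the limit.
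\end{proof}

\section{Disc Lemma}\label{s7}

Let $p$ be given by Lemma \ref{chain} and put $g=g_p$. Fix $l$ and drop it from the notation. Since the chain is closed at every critical time, the points $y_n=\psi_{c_n}(\xi_n,\eta_n)$ form an orbit of $g$.

\begin{lem}[Disc Lemma]\label{disc}
A small disc $D$ centered at $y_0$ is a wandering domain of $g$. The diameter of $g^n(D)$ tends to zero exponentially, and \eqref{rate} holds.
\end{lem}

\begin{proof}
\emph{Step 1: tracking.}
By uniqueness in Lemma \ref{broken}, the chain $(f^n(x))_n$ yields the orbit of $x_g$. If $n$ is at distance $j\ge1$ from the windows, Lemma \ref{broken}(2) gives $\dist(y_n,g^n(x_g))=O(\theta^j)$. By \eqref{times}, only $O(\log N)$ windows meet $[0,N]$, and each has length $O((\log N)^2)$. Therefore
\begin{equation}\label{track}
\sum_{n=0}^{N-1}\dist(y_n,g^n(x_g))=O\big((\log N)^3\big).
\end{equation}
Put $M_n=Dg^n(y_0)$. From \eqref{track} and \eqref{nu},
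\begin{equation}\label{det}
|\det M_n|\le e^{-\nu n+o(n)} .
\end{equation}

\smallskip
\noindent\emph{Step 2: almost conformality.}
Let $e_n,e_n'\in T_{y_n}M$ be the vectors with coordinates $(1,\alpha_n)$ and $(\beta_n,1)$. Their lengths, and the angle between them, are uniformly bounded away from degeneracy. At a non-critical time, \eqref{G} gives
\[
Dg\,e_n=(A_n+O(\eps))\,e_{n+1},\qquad Dg\,e'_n=(B_n+O(\eps))\,e'_{n+1}.
\]
At a critical time, \eqref{swap} gives $Dg\,e_n=e'_{n+1}$ and $Dg\,e_n'=e_{n+1}$. So $M_n$ maps $e_0$ and $e_0'$ to multiples of $e_n$ and $e_n'$, in some order. Let $a_n$ and $a_n'$ be the moduli of the two factors. Then
\[
\log\frac{a_n}{a_n'}=\sum_{i=0}^{n-1}\pm\varphi(f^i(x))+O(\eps n)+O\big((\log n)^3\big),
\]
where the sign changes at each critical time, and the last term accounts for the windows.

Let $t_k\le n<t_{k+1}$. By \eqref{times}, up to an error $O(k)$, the signed sum consists of an alternating sum of the increasing numbers $e^{\eps j}(e^\eps-1)$, $j<k$, and a last term of modulus at most $e^{\eps k}(e^\eps-1)$. Its modulus is thus at most $4\eps e^{\eps k}+O(k)$. Since $e^{\eps k}\le S(n)\le n\max\varphi$, we obtain
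\begin{equation}\label{conf}
|\log(a_n/a_n')|\le C_2\eps n+o(n),
\end{equation}
where $C_2$ depends only on $f$ and the norms. We require $6C_2\eps<\nu$.

The singular values of $M_n$ are comparable to $a_n$ and $a_n'$. Hence \eqref{det} and \eqref{conf} give
\begin{equation}\label{sum}
\|M_n\|\le\|M_n\|^2\|M_n^{-1}\|\le C|\det M_n|^{1/2}e^{\frac32|\log(a_n/a_n')|}=O(e^{-\nu n/4}).
\end{equation}

\smallskip
\noindent\emph{Step 3: contraction of a disc.}
We use Lyapunov's classical variation of constants argument. For $y$ near $y_0$, put $w_n=\exp_{y_n}^{-1}(g^n(y))$ and $v_n=M_n^{-1}w_n$. As long as $w_n$ is small, $w_{n+1}=Dg(y_n)w_n+O(|w_n|^2)$. Hence
\[
|v_{n+1}-v_n|\le\epsilon_n|v_n|^2,\qquad \epsilon_n=C\|M_n\|^2\|M_n^{-1}\| .
\]
By \eqref{sum}, $\sum\epsilon_n<\infty$. Choose $\varrho>0$ with $4\varrho\sum\epsilon_n\le1$ and with $\varrho\sup_n\|M_n\|$ small. If $|v_0|<\varrho$, induction gives $|v_n|\le2\varrho$, and so $|w_n|\le2\varrho\|M_n\|$, for all $n$. Thus the disc $D$ of radius $\varrho$ satisfies $\diam g^n(D)=O(e^{-\nu n/4})$. Together with \eqref{track}, this proves \eqref{rate}.

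\smallskip
\noindent\emph{Step 4: wandering.}
If $g^i(D)$ met $g^{i+j}(D)$ for some $j\ge1$, then $\dist(y_n,y_{n+j})$ would tend to zero. But for $n=t_k$ with $k$ large, \eqref{sep} gives $u(y_n)\le1$ and $u(y_{n+j})\ge2$. So the forward images of $D$ are pairwise disjoint. The $\omega$-limit set of $D$ meets both $\Lambda_g$ and the set $\{u\le1\}$, which is disjoint from $\Lambda_g$. Hence it is not a periodic orbit.
\end{proof}

\section{Proofs of main results}\label{s8}

\begin{proof}[Proof of Theorem \ref{B}]
Given a $C^r$ neighborhood $\mathcal V$ of $f$, apply Proposition \ref{prep} with $T$ as in \eqref{T}. Then apply Lemma \ref{chain} with $k_0$ so large that $g_p\in\mathcal V$. Lemma \ref{disc} provides $D_l$ for each $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Theorem \ref{B} gives (3)$\Rightarrow$(1), and (1)$\Rightarrow$(2) is immediate.

For (2)$\Rightarrow$(3), note that every $C^1$ diffeomorphism $g$ satisfies $\int|\det Dg^n|\,d\mathrm{Leb}=\mathrm{Leb}(M)$. The set where $|\det Dg^n|\ge n^2$ therefore has measure at most $n^{-2}\mathrm{Leb}(M)$. By the Borel--Cantelli lemma, $\bar J_g\le0$ almost everywhere. If $d_W(\delta^n_{y,g},\delta^n_{x_g,g})\to0$, then $\bar J_g(y)=\bar J_g(x_g)$, because $J_g$ is continuous. So (2) yields maps $g\to f$ with $\bar J_g(x_g)\le0$, and \eqref{cont} gives (3). This argument does not use the tangency.

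Finally, suppose that no periodic orbit of $\Lambda$ expands area. By the density of periodic measures \cite{S74}, $\int J_f\,d\mu\le0$ for all $\mu\in\mathcal P_f(\Lambda)$. Hence $\bar J_f\le0$ on $\Lambda$. The converse is (3) applied to periodic points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stat}]
Apply Sigmund's results \cite{S74} on a mixing component of $\Lambda$, and average over the cycle of components. This shows that each $\mu_l$ is the limit of the empirical measures of some point of $\Lambda$. It also gives a point of $\Lambda$ whose empirical measures accumulate on all of $\mathcal P_f(\Lambda)$. These properties pass to continuations. Since $\bar J_f\le0$ on $\Lambda$, Theorem \ref{B} applies to this countable set of points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The implication (3)$\Rightarrow$(1) follows from Theorem \ref{B} and Remark \ref{dense}, and (1)$\Rightarrow$(2) is immediate.

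Assume (2). The proof of Theorem \ref{A} shows that no periodic orbit of $\Lambda_f$ expands area. Fix a periodic point $P$ of the horseshoe. Suppose that its orbit has no homoclinic tangency for any map in a non-empty open set $\mathcal V\subset\mathcal U$. We use three known results.
\begin{itemize}
\item For $C^1$-generic $f$, the chain recurrence class of $P$ equals its homoclinic class \cite{BC}.
\item If the homoclinic class of a saddle is non-trivial and has no dominated splitting of the index of the saddle, then an arbitrarily $C^1$-small perturbation creates a homoclinic tangency for its orbit \cite{G}.
\item Let a compact invariant set of a $C^1$ diffeomorphism $g$ have a dominated splitting $E\oplus F$. For Lebesgue almost every $y$ whose $\omega$-limit set lies in that set, every limit $\mu$ of $(\delta^n_{y,g})_n$ satisfies $h_\mu(g)\ge\int\log|\det Dg|_F|\,d\mu$ \cite[Appendix A]{CYZ}.
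\end{itemize}
By the first two, for some $f\in\mathcal V$ the chain recurrence class of $P$ has a dominated splitting. Chain recurrence classes vary upper semicontinuously and domination is open, so the same holds for all $g$ near $f$.

By pluripotency at $P$, some such $g$ has a positive measure set of points $y$ whose empirical measures converge to the periodic measure $\mu$ of $P_g$. The $\omega$-limit set of such a point is chain transitive and contains $P_g$, so it lies in the class of $P_g$. The third result now says that $0=h_\mu(g)$ is at least the positive Lyapunov exponent of $P_g$, a contradiction. Thus tangencies of the orbit of $P$ are dense in $\mathcal U$. This proves (3), and also the ``only if'' part of the last assertion.

Conversely, suppose that the orbit of a saddle $P$ has tangencies for a dense subset of a non-empty open set. After shrinking this set, the orbit has a transverse homoclinic point and a Jacobian of modulus different from $1$. After passing to inverses if necessary, it contracts area. It then lies in a horseshoe whose orbits spend so large a proportion of their time near the orbit of $P$ that all its periodic orbits contract area, robustly. This horseshoe satisfies (3) on a smaller open set.
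\end{proof}

\begin{thebibliography}{KLNSV}

\bibitem[ABCD]{ABCD} F. Abdenur, C. Bonatti, S. Crovisier and L. J. D\'iaz, \emph{Generic diffeomorphisms on compact surfaces}, Fund. Math. \textbf{187} (2005), 127--159.

\bibitem[BB]{BB23} P. Berger and S. Biebler, \emph{Emergence of wandering stable components}, J. Amer. Math. Soc. \textbf{36} (2023), 397--482.

\bibitem[Bo]{Bo} J. Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 1667--1696.

\bibitem[BC]{BC} C. Bonatti and S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. \textbf{158} (2004), 33--104.

\bibitem[BT]{BT} H. W. Broer and F. M. Tangerman, \emph{From a differentiable to a real analytic perturbation theory, applications to the Kupka Smale theorems}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 345--362.

\bibitem[CV]{CV01} E. Colli and E. Vargas, \emph{Non-trivial wandering domains and homoclinic bifurcations}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1657--1681.

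\bibitem[CYZ]{CYZ} S. Crovisier, D. Yang and J. Zhang, \emph{Empirical measures of partially hyperbolic attractors}, Comm. Math. Phys. \textbf{375} (2020), 725--764.

\bibitem[G]{G} N. Gourmelon, \emph{Generation of homoclinic tangencies by $C^1$-perturbations}, Discrete Contin. Dyn. Syst. \textbf{26} (2010), 1--42.

\bibitem[HKY]{HKY} B. R. Hunt, I. Kan and J. A. Yorke, \emph{When Cantor sets intersect thickly}, Trans. Amer. Math. Soc. \textbf{339} (1993), 869--888.

\bibitem[KLNS]{KLNS} S. Kiriki, X. Li, Y. Nakano and T. Soma, \emph{A robust obstruction to full strong pluripotency for wild blender-horseshoes}, arXiv:2604.24063.

\bibitem[KLNSV]{KLNSV} S. Kiriki, X. Li, Y. Nakano, T. Soma and E. Vargas, \emph{Takens' Last Problem and strong pluripotency}, Nonlinearity \textbf{38} (2025), 085007.

\bibitem[KLY]{KLY} S. Kiriki, X. Li and K. Yamamoto, \emph{Pluripotency and Anosov dynamics}, arXiv:2610.30636.

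\bibitem[KNS]{KNS} S. Kiriki, Y. Nakano and T. Soma, \emph{Pluripotency of wandering dynamics}, arXiv:2404.00337.

\bibitem[KS]{KS17} S. Kiriki and T. Soma, \emph{Takens' last problem and existence of non-trivial wandering domains}, Adv. Math. \textbf{306} (2017), 524--588.

\bibitem[N]{N79} S. Newhouse, \emph{The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{50} (1979), 101--151.

\bibitem[PT]{PT} J. Palis and F. Takens, \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, 1993.

\bibitem[S]{S74} K. Sigmund, \emph{On dynamical systems with the specification property}, Trans. Amer. Math. Soc. \textbf{190} (1974), 285--299.

\bibitem[ST]{ST} T. Soma and S. Tomizawa, \emph{$C^1$-robust strong pluripotency for blender-horseshoes}, arXiv:2608.22784.

\bibitem[T]{T08} F. Takens, \emph{Orbits with historic behaviour, or non-existence of averages}, Nonlinearity \textbf{21} (2008), T33--T36.

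\end{thebibliography}

\end{document}
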